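\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wC}{\widehat{\C}}
\newcommand{\ts}{\widetilde{\sigma}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\begin{document}

\title[A Thurston theorem for Schwarz reflections]{A Thurston theorem for Schwarz reflections and algebraic correspondences}
\author{Claude}
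\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which topological patterns are realized by postcritically finite Schwarz reflection maps. The underlying quadrature domains may be any finite number of domains of any connectivity, with cusps and double points, and the conformal type of the droplet is prescribed. A pattern is realized if and only if it has no Thurston obstruction and no periodic arc joining singular points. The realization is unique up to a M\"obius map. The same statements hold for the holomorphic boundary involutions that generate algebraic correspondences of Bullett--Penrose type, on compact Riemann surfaces of any genus. The circle packing theorem and Koebe's uniformizations by circle domains and by Schottky groups are instances without critical points.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

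\subsection{Quadrature domains, and the realization problem}
A domain $\Omega\subsetneq\wC$ with $\Int\overline\Omega=\Omega$ is a \emph{quadrature domain} if the identity map of $\partial\Omega$ extends to an anti-meromorphic map of $\Omega$. A finite disjoint union $D$ of such domains carries a \emph{Schwarz reflection} $\sigma:\overline D\to\wC$. It can be iterated until the orbit falls into the \emph{droplet} $T=\wC\setminus D$. Lee and Makarov \cite{LM16} used this dynamical system to bound the connectivity of quadrature domains. Lee, Lyubich, Makarov and Mukherjee \cite{LLMM1,LLMM2} then showed that it combines the behavior of anti-rational maps with that of reflection groups.

In rational dynamics, maps with prescribed combinatorics are supplied by Thurston's theorem \cite{DH93}. The authors of \cite{LLMM2} point out that no such theorem is at their disposal, since $\sigma$ is not a branched covering of the sphere. They classify the geometrically finite maps of one family, the circle-and-cardioid family, by a detailed study of its parameter rays. Later constructions start from a given anti-rational map or group and modify it by surgery. The general question has remained: \emph{which topological patterns come from Schwarz reflections?} We answer it for all patterns with finite critical orbits.

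\subsection{Boundary involutions and correspondences}
By Gustafsson's construction \cite{Gus83}, a Schwarz reflection has the form
\begin{equation}\label{sigma_eq}
\sigma=R\circ\eta\circ(R|_{X^+})^{-1}.
\end{equation}
Here $X$ is a compact Riemann surface, $\eta$ is an anti-holomorphic involution exchanging two halves $X^\pm$ of $X$, and $R$ is a meromorphic function that is injective on the interior of $X^+$.

If $\eta$ is instead holomorphic, formula \eqref{sigma_eq} defines a meromorphic map that acts on the boundary of its domain as an involution. These are the \emph{B-involutions} of \cite{LLM24}, where the components of $D$ are assumed simply connected. In both cases
$$\{(x,y)\in X\times X:\ R(y)=R(\eta(x)),\ y\ne\eta(x)\}$$
defines an algebraic correspondence. The matings of polynomials with groups in \cite{BP94,LLM24} are of this form. We treat the two cases together.

\subsection{Main results}
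A \emph{model} is a map \eqref{sigma_eq} in which $X,\eta,R$ are merely topological. Let $\Sigma$ be the set of cusps and double points of $\partial D$, and let $P$ be the postcritical set. We consider models for which $P$ is finite, so that each critical orbit is eventually periodic or ends in the droplet. Two things can go wrong. A \emph{Thurston obstruction} is a system of closed curves in $D\setminus P$ whose transition matrix has spectral radius at least one. A \emph{Levy arc} is an essential arc in $D\setminus P$, with ends in $\Sigma$, that is homotopic to one of its iterated lifts. Precise definitions are given in Section~\ref{models_sec}.

\begin{theorem}[Realization]\label{thm_real}
Let $\sigma$ be a postcritically finite model, with any conformal structure on its droplet. Then $\sigma$ is equivalent to a conformal model if and only if it has no Thurston obstruction and no Levy arc.
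\end{theorem}

\begin{theorem}[Rigidity]\label{thm_rigid}
Two equivalent postcritically finite conformal models are conjugate by a M\"obius map, which agrees with the equivalence on the droplet.
\end{theorem}

Thus postcritically finite Schwarz reflections, up to M\"obius conjugacy, are in bijection with the equivalence classes of unobstructed orientation-reversing models with a conformal structure on the droplet. There is no restriction on the degree, on the topology of $D$ or of $T$, or on the connectivity of the limit set.

When the critical values lie in the droplet and the components of $D$ are disks, the criterion is a finite check. A \emph{sector} is a local component of $D$ at a point of $\Sigma$.

\begin{corollary}[Critical values in the droplet]\label{cor_escape}
Suppose that the components of $D$ are simply connected and that all critical values of $\sigma$ lie in $\Int T$. Then $\sigma$ is equivalent to a conformal model if and only if no component of $\sigma^{-2}(D)$ reaches the vertices of two different sectors.
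\end{corollary}

If there are no critical points, this contains the circle packing theorem with prescribed interstices, Koebe's theorem on finitely connected circle domains, and Schottky uniformization (see Section~\ref{appl_sec}). Another consequence is a counterpart of Maskit's construction of cusped Kleinian groups \cite{Mas70}.

\begin{corollary}[Pinching the droplet]\label{cor_pinch}
Let $\sigma$ be a postcritically finite Schwarz reflection. Let $\sigma'$ be the model obtained by pinching finitely many disjoint crosscuts of $T\setminus(\Sigma\cup P)$ to double points. Then $\sigma'$ is equivalent to a Schwarz reflection if and only if it has no Levy arc.
\end{corollary}

We do not treat infinite critical orbits. In particular, the rigidity conjecture for periodically repelling maps recorded in \cite{LLMM2} is not addressed here.

\subsection{Relation to earlier work}
The closest realization results concern special patterns. Lazebnik, Makarov and Mukherjee \cite{LMM21} realize the extremal univalent polynomials by pinching. Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN} use David surgery to replace Fatou components of a given anti-rational map by reflection group dynamics, and they characterize the mateable pairs of postcritically finite anti-polynomials and necklace groups. Luo, Lyubich and Mukherjee \cite{LLM24} realize matings of large classes of (anti-)polynomials with certain fixed external maps. Rashmita and Mukherjee \cite{RM25} build some extremal multiply connected quadrature domains, and Lazebnik \cite{Laz26} describes hyperbolic Schwarz reflections as matings. In Theorem~\ref{thm_real} no rational map or group is given in advance, and the criterion is intrinsic.

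The proof rests on the theorem of Cui--Tan and Zhang--Jiang on sub-hyperbolic maps \cite{CT11,CT18,ZJ09}, and it borrows several ideas. Trading a non-singular droplet for an attracting basin goes back to \cite{LM16}. Levy arcs are analogues of the connecting arcs of \cite{CT18}, where parabolic points are also first opened and then closed again. The intersection count in Proposition~\ref{open_unobstructed} follows Pilgrim and Tan \cite{PT98}. Realizing an orientation-reversing map through its second iterate is an idea used in \cite{Gey20,LLM22}. The David surgery is modeled on \cite{Hai98,LMMN}.

\subsection{Organization of the paper}
Section~\ref{back_sec} states the results that we quote, and Section~\ref{models_sec} contains the definitions. In Section~\ref{conf_sec} we show that conformal models are unobstructed and prove Theorem~\ref{thm_rigid}. The existence proof has three stages. In Section~\ref{open_sec} the singular points are turned into repelling periodic points. In Section~\ref{rational_sec} the resulting map is embedded in an (anti-)rational map of much larger degree. In Section~\ref{close_sec} the droplet is restored. The corollaries are proved in Section~\ref{appl_sec}.

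\section{Background}\label{back_sec}

\noindent\textbf{Notation.} We write $g^k$ for the $k$-th iterate of $g$. The prefix ``(anti-)'' is to be read when the model reverses orientation. The word \emph{quasiregular} is used for both orientations.

\subsection{Thurston matrices}
Let $Y'\subset Y$ be punctured surfaces and let $g:Y'\to Y$ be a finite covering. A \emph{multicurve} in $Y$ is a finite non-empty family $\Gamma=\{\gamma_i\}$ of disjoint, pairwise non-homotopic simple closed curves, none of which bounds a disk or a once-punctured disk. Its \emph{Thurston matrix} for $g$ is
$$M_{ij}=\sum_{\gamma'}\frac1{\deg(g:\gamma'\to\gamma_j)},$$
where $\gamma'$ runs over the components of $g^{-1}(\gamma_j)$ homotopic to $\gamma_i$ in $Y$. We call $\Gamma$ an \emph{obstruction} for $g$ if $M$ has spectral radius at least $1$. Every obstruction contains one whose matrix is irreducible.

\subsection{Sub-hyperbolic maps}
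Let $F$ be an orientation-preserving branched self-covering of $\wC$, and let $P_F$ be the closure of the union of the orbits of its critical values. Assume that $P_F$ has a single accumulation point $b$, that $F$ is holomorphic near $b$, and that $b$ is an attracting fixed point. A \emph{c-equivalence} between two such maps $F,F'$ is a pair of orientation-preserving homeomorphisms $\phi,\psi$ with $\phi\circ F=F'\circ\psi$, which are holomorphic near $b$ and isotopic relative to $P_F$ and a neighborhood of $b$.

\begin{theorem}[{\cite[Theorem~1.1]{CT11}, \cite[Theorems~1.1,~1.2]{CT18}, \cite{ZJ09}}]\label{CT_thm}
If $F$ has no obstruction in $\wC\setminus P_F$, then it is c-equivalent to a rational map. Two c-equivalent rational maps of this kind are conjugate by a M\"obius map in the isotopy class of the c-equivalence.
\end{theorem}

\subsection{David homeomorphisms}
The \emph{dilatation} of a Beltrami coefficient $\mu$ is $K_\mu=(1+|\mu|)/(1-|\mu|)$.

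\begin{theorem}[{\cite{Dav88}, \cite[Chapter~20]{AIM09}}]\label{David_thm}
Suppose that the spherical area of $\{K_\mu>t\}$ is at most $Ce^{-\alpha t}$ for some $C,\alpha>0$ and all $t$. Then there is an orientation-preserving homeomorphism $h$ of $\wC$, of class $W^{1,1}_{\rm loc}$, with Beltrami coefficient $\mu$. On any open set, any other such homeomorphic solution is $h$ followed by a conformal map.
\end{theorem}

\section{Models and their obstructions}\label{models_sec}

\subsection{Topological models}

\begin{definition}\label{model_def}
Let $X$ be a closed oriented surface, possibly disconnected, with an involution $\eta$. Let $X^+$ be a compact subsurface with non-empty boundary such that $X^-:=\eta(X^+)$ satisfies $X^+\cup X^-=X$ and $X^+\cap X^-=\partial X^+$. Let $R:X\to S^2$ be an orientation-preserving branched covering of degree $n\ge2$. We require the following.
\begin{enumerate}
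\item $R$ is injective on $X^+$, except that it identifies finitely many pairs of non-critical points of $\partial X^+$. The critical points on $\partial X^+$ are simple.
\item Either $\eta$ reverses orientation and fixes $\partial X^+$ pointwise, or $\eta$ preserves orientation, permutes the identified pairs, and permutes the critical points on $\partial X^+$.
\end{enumerate}
Put $D=R(\Int X^+)$. The map $\sigma:\overline D\to S^2$ given by \eqref{sigma_eq} is called a \emph{model}.
\end{definition}

The images of the critical points on $\partial X^+$ are the \emph{cusps}, and the images of the identified pairs are the \emph{double points}. Together they form the \emph{singular set} $\Sigma$. We put $T=S^2\setminus D$ and $T^0=T\setminus\Sigma$.

The local components of $D$ at a singular point are its \emph{sectors}, and those of $T^0$ are its \emph{horns}. A cusp has one of each and a double point has two of each. Sectors correspond to the points of $\partial X^+$ over $\Sigma$. The map $\sigma|_{\partial D}$ is an involution. It sends the two sides of a horn $H$ to the two sides of a horn $H'$, and $H'=H$ in the orientation-reversing case. Each sector contains exactly one lift of itself under $\sigma^2$ with the same vertex. We call the corresponding inverse branch the \emph{local branch} of $\sigma^{-2}$.

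The map $\sigma:\sigma^{-1}(D)\to D$ is a branched covering of degree $n-1$. The \emph{postcritical set} $P$ is the union of the orbits of the critical values of $\sigma|_D$, an orbit being stopped when it enters $T$. The model is \emph{postcritically finite} if $P$ is finite and disjoint from $\partial D\setminus\Sigma$. Critical orbits are allowed to land in $\Sigma$.

\begin{definition}\label{structure_def}
A \emph{conformal structure on the droplet} is a structure of bordered Riemann surface on $T^0$ with two properties. First, $\sigma|_{\partial T^0}$ is real-analytic. Second, each horn has a conformal coordinate $u$ onto the half-strip $\{|\re u|\le\frac12,\ \im u\ge0\}$, and $\sigma$ preserves $\im u$ on the sides of the horns.
\end{definition}

In the orientation-reversing case, this only says that the horns are boundary punctures of $T^0$. In the other case, it makes $T^0/\sigma$ an orbifold of finite type with punctures at the horns.

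Two postcritically finite models $\sigma,\sigma'$ with such structures are \emph{equivalent} if there are orientation-preserving homeomorphisms $\phi_0,\phi_1$ of the sphere, sending $T$ onto $T'$ and conformal on $\Int T$, such that
$$\phi_0\circ\sigma=\sigma'\circ\phi_1\ \text{ on }\overline D,\qquad \phi_0\text{ is isotopic to }\phi_1\text{ rel }T\cup P.$$

\subsection{Conformal models}

\begin{definition}\label{conf_def}
A model on $\wC$ is \emph{conformal} if the following hold.
\begin{enumerate}
\item $X$ is a Riemann surface, $R$ is holomorphic, and $\eta$ is (anti-)holomorphic.
\item $\partial D\setminus\Sigma$ is real-analytic, and the structure that $T^0$ inherits from $\wC$ is as in Definition~\ref{structure_def}.
\item Each sector has a \emph{Fatou coordinate}. By this we mean a conformal coordinate $\zeta$, defined on a neighborhood $V$ of the vertex in the sector and tending to $\infty$ at the vertex, such that the local branch of $\sigma^{-2}$ maps $V$ into itself and is given by $\zeta\mapsto\zeta+2$.
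\end{enumerate}
\end{definition}

A conformal orientation-reversing model is the Schwarz reflection of a union of quadrature domains. Conversely, consider finitely many disjoint quadrature domains whose closures do not cover the sphere, other than a single round disk. Their Schwarz reflection is a model satisfying (1) and (2), by \cite{Gus83,Sak91}; see also \cite[\S2]{RM25}. Lemma~\ref{fatou_auto} shows that (3) is automatic if it is postcritically finite.

\subsection{Obstructions}
A \emph{Thurston obstruction} of a postcritically finite model is an obstruction for $\sigma^2$ in $D\setminus P$. Curves parallel to $\partial D$ are allowed.

Consider arcs in $D\setminus P$ that join the vertex of a sector to the vertex of a sector. We regard them as paths in $X^+$, up to homotopy with fixed ends and with interior in $D\setminus P$. Such an arc is \emph{essential} if it is not homotopic to a constant path. For example, a loop around one point of $P$ is essential. A \emph{Levy arc} is an essential arc that is homotopic to one of its lifts under an iterate of $\sigma$. The existence of a Thurston obstruction, or of a Levy arc, is invariant under equivalence.

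\medskip
\noindent\textbf{Examples.} i) In the circle-and-cardioid family, $X$ consists of two spheres on which $R$ has degrees $2$ and $1$. There is one cusp and one double point.

ii) If $D$ is an annulus and $n=2$, then the core curve of $D$ is a Thurston obstruction.

iii) If $D$ consists of two disks, each of degree one, that touch twice, then an arc joining the two contacts is a Levy arc.

\section{Conformal models: necessity and rigidity}\label{conf_sec}

\subsection{Dynamics at the singular points}

\begin{lemma}\label{fatou_auto}
Every sector of a postcritically finite Schwarz reflection has a Fatou coordinate.
\end{lemma}

\begin{proof}
Let $j$ be the non-trivial germ of an involution with $R\circ j=R$, defined near the points of $\partial X^+$ over $\Sigma$. At the given sector, choose a coordinate $w$ on $X$ in which $\eta(w)=\overline w$ and $X^+$ is the upper half-plane. Then $\sigma^2$ is given by the holomorphic germ $g=(j\circ\eta)^2$. We have $g'(0)=1$. At a cusp this is because $j'(0)=-1$, and at a double point it is because $g$ is a product of reflections in two tangent arcs.

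The germ $g^{-1}$ sends non-zero real points into the open upper half-plane, so $g(w)=w+aw^{k+1}+\cdots$ with $a\ne0$. Since $\eta\circ g\circ\eta=g^{-1}$, the number $a$ is imaginary. It follows that $k$ is odd and $\im a<0$.

If $k\ge3$, then $\arg w=3\pi/(2k)$ is an attracting direction inside $D$. By Fatou's argument, its basin contains a critical point, whose orbit is infinite (see \cite[\S10]{Mil06}, \cite[\S3]{RM25}). Hence $k=1$, and the repelling direction is vertical. A suitable multiple of the repelling Fatou coordinate of $g$ has the required properties.
\end{proof}

For the rest of this section, $\sigma$ is a postcritically finite conformal model.

Extend the coordinate $u$ of a horn across the side $\re u=\frac12$ by pulling back under $\sigma$. For large $\im u$, the strip $\frac12\le\re u<\frac52$ lies in the closure of the adjacent sector. It is a fundamental domain there for the local branch of $\sigma^{-2}$, which acts as $u\mapsto u+2$. So $\zeta$ induces a univalent map from a half-infinite cylinder into $\C/2\Z$. The same holds at the side $\re u=-\frac12$, with $-u$ in place of $u$. Therefore, along the two sides of a sector,
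\begin{equation}\label{asymp}
\zeta=\pm u+\mathrm{const}+o(1),\qquad d\zeta/du\to\pm1\qquad(\im u\to\infty).
\end{equation}
Thus $\zeta(V)$ is the region to the right of a curve that is asymptotic to vertical lines at both ends. In particular, no forward orbit in $D$ stays near $\Sigma$ forever.

\subsection{Absence of obstructions}

\begin{proposition}\label{necessity}
A postcritically finite conformal model has no Levy arc and no Thurston obstruction.
\end{proposition}

\begin{proof}
Suppose that $\alpha$ is a Levy arc. We may assume that it is homotopic to a lift $\alpha'$ under an even iterate $\sigma^{2p}$. Let $\D$ be the universal cover of the component of $D\setminus P$ containing $\alpha$. A lift of $\alpha$ to $\D$ has ideal endpoints $e_1,e_2$, and these are distinct because $\alpha$ is essential.

The branch of $\sigma^{-2p}$ sending $\alpha$ to $\alpha'$ continues along all paths in $D\setminus P$. It lifts to a holomorphic map $g:\D\to\D$ that sends the lift of $\alpha$ to the lift of $\alpha'$ with the same endpoints. Near each $e_i$, the map $g$ is $\zeta\mapsto\zeta+2p$ in a Fatou coordinate. So some orbits of $g$ converge to $e_1$ and others to $e_2$. This contradicts the Schwarz lemma.

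Now suppose that $\Gamma$ is an irreducible Thurston obstruction, and choose a positive vector $v$ with $Mv\ge v$. We adapt the usual length--area argument (compare \cite[Appendix~B]{McM94}). By Strebel's theorem \cite[\S21]{Str84}, each component $Y$ of $D\setminus P$ meeting $\Gamma$ carries a quadratic differential $q_Y$ with closed trajectories, whose cylinders have core curves $\gamma_i\subset Y$ and moduli $t_Yv_i$, for some $t_Y>0$. Take $Y$ with $t_Y$ minimal, and let $\ell_i$ be the circumferences of its cylinders.

Pull back the cylinders of all the components by $\sigma^2$. We get disjoint annuli, and those homotopic to $\gamma_i$ have total modulus $m_i\ge t_Y(Mv)_i\ge t_Yv_i$. Every curve homotopic to $\gamma_i\subset Y$ has $q_Y$-length at least $\ell_i$. The annuli lie in $\sigma^{-2}(D)$, which misses an open subset of $Y$. Hence
$$\sum_{\gamma_i\subset Y}\ell_i^2m_i<\int_Y|q_Y|=\sum_{\gamma_i\subset Y}\ell_i^2\,t_Yv_i,$$
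a contradiction.
\end{proof}

\subsection{Rigidity}
The \emph{tiling set} of $\sigma$ is the open set $\bigcup_{k\ge0}\sigma^{-k}(T^0)$.

\begin{lemma}\label{zero_area}
Almost every point lies in the tiling set or in the basin of a super-attracting cycle.
\end{lemma}

\begin{proof}
The map $\sigma:\sigma^{-1}(D\setminus P)\to D\setminus P$ is a covering, and its domain contains no component of $D\setminus P$. So $\sigma$ strictly expands the hyperbolic metric of $D\setminus P$. As for rational maps \cite[Corollary~14.5]{Mil06}, a cycle in $P\cap D$ is super-attracting or repelling.

Let $\Lambda$ be the set of points whose orbit stays in $D\setminus P$ and is not attracted to a super-attracting cycle. Only countably many points land in $\Sigma$ or on a repelling cycle of $P$, so it suffices to show that $\Lambda$ has zero area.

Let $z\in\Lambda$. Its orbit avoids a neighborhood of each regular boundary point, and it cannot stay near $\Sigma\cup P$ forever. Thus $\sigma^{k}(z)\to y\in D\setminus P$ along a sequence of times $k$, and the hyperbolic derivative of $\sigma^k$ at $z$ tends to infinity. Join $y$ to a small disk in the tiling set by a finite chain of disks in $D\setminus P$. Pull this chain back along the orbit of $z$. By the Koebe distortion theorem, the tiling set occupies a definite proportion of arbitrarily small disks centered at $z$. So $z$ is not a density point of $\Lambda$.
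\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rigid}]
Let $(\phi_0,\phi_1)$ be an equivalence between $\sigma$ and $\sigma'$. The map $\phi_0|_T$ is analytic on $\partial T^0$. We may use $u\circ\phi_0^{-1}$ as the coordinate on the horns of $\sigma'$. By \eqref{asymp}, in Fatou coordinates, $\phi_0$ is asymptotic to a translation along each side of each sector, with derivative tending to $1$. So it extends quasiconformally to the sectors. After an isotopy rel $T\cup P$, which we lift to an isotopy of $\phi_1$, we may assume that $\phi_0$ is $K$-quasiconformal on $\wC$ and conformal near the super-attracting cycles.

Lift repeatedly. We obtain homeomorphisms $\phi_k$, equal to $\phi_0$ on $T$, with $\phi_k\circ\sigma=\sigma'\circ\phi_{k+1}$. They are all $K$-quasiconformal, since $\partial D$ is a finite union of analytic arcs and points. On each compact subset of the tiling set they are eventually independent of $k$ and conformal. On each compact subset of a super-attracting basin they are eventually conformal.

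By Lemma~\ref{zero_area} and Weyl's lemma, a subsequential limit is a M\"obius map. It equals $\phi_0$ on $T$ and conjugates $\sigma$ to $\sigma'$ on the tiling set. By analytic continuation, it is a conjugacy on all of $\overline D$.
\end{proof}

\section{Opening the singular points}\label{open_sec}

In Sections~\ref{open_sec}--\ref{close_sec}, $\sigma$ is a postcritically finite model with no Thurston obstruction and no Levy arc, and a conformal structure on its droplet is fixed.

\subsection{A normal form}
For $\im u\ge0$ and $|\re u|\ge\frac12$, put
$$\tau(u)=u-\sgn(\re u)\qquad\text{or}\qquad\tau(u)=\sgn(\re u)-\overline u,$$
according as $\sigma$ preserves or reverses orientation. For $r$ large and $0\le\theta\le\pi$, put
$$m(re^{i\theta})=2^{-r}e^{i(\pi/2-\theta)/2}.$$
This orientation-preserving map sends a neighborhood of $\infty$ in the upper half-plane onto a wedge $|\arg z|\le\pi/4$ at $0$. Its dilatation is
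\begin{equation}\label{m_dil}
O(|u|)=O\bigl(\log(1/|z|)\bigr),\qquad z=m(u).
\end{equation}
For large real $u$, the map $m$ conjugates $\tau$ to $z\mapsto2z$ or to $z\mapsto2\overline z$.

\begin{lemma}\label{normal_form}
Up to equivalence, and after shortening the horns, we may assume the following.
\begin{enumerate}
\item The coordinate $u$ of each horn $H$ extends to a homeomorphism from a set $W_H$ onto the closed upper half-plane, with $W_H\cap T=H$. The sets $W_H$ are pairwise disjoint and miss $P\cup\Sigma$, and $\sigma:W_H\cap\overline D\to W_{H'}$ is given by $\tau$.
\item Near each $s\in\Sigma$ there is a chart $z$, with $z(s)=0$, such that $z=\pm m(u)$ on the one or two sets $W_H$ at $s$. Outside these sets, $\sigma$ is given near $s$ by a linear map $A(z)=\pm2z$ or $A(z)=2\overline z$ from the chart at $s$ to the chart at $\sigma(s)$.
\item The sphere is $\wC$, the charts $z$ are conformal, and the boundaries of $D$ and of the $W_H$ are piecewise smooth off $\Sigma$. On compact sets missing $\Sigma$, the map $\sigma$ is quasiregular, and the coordinates $u$ and the given structure on $T^0$ have bounded dilatation.
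\end{enumerate}
\end{lemma}

\begin{proof}
Replace $u$ by $u-iy$, with $y$ large. We can then choose the sets $W_H$ and the charts $z$ inside small neighborhoods of the singular points, compatibly with the given coordinates on the horns. The formulas in (1) and (2) agree where they overlap.

At a sector $x\in\partial X^+$, these formulas define a map of a closed half-disk in $X^+$. This map covers, in order, a horn, a sector and a horn at the image point. Hence it lifts through $R$ to an embedding into $X^-$ near $\eta(x)$, and the lift agrees with $\eta$ on $\partial X^+$. By Alexander's trick, the lift differs from $\eta$ by a homeomorphism of $X^+$ that is supported near $x$ and isotopic to the identity rel $\partial X^+\cup P$. Precomposing $\sigma$ with these homeomorphisms gives (1) and (2). Smoothing away from $\Sigma$ gives (3).
\end{proof}

\subsection{The opened map}
Let $W$ be the union of $\Sigma$ and all the $W_H$. An inequality in $u$ will denote the subset of $\bigcup W_H$ where it holds. Define
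$$L=D\cup\Sigma\cup\{|u|>\tfrac12\},\qquad Q=\wC\setminus L,\qquad E=\bigl(\sigma^{-1}(L)\setminus W\bigr)\cup\Sigma\cup\{|u|>\tfrac32\}.$$
Thus $Q$ is the droplet with its horns cut off. The sets $L$ and $E$ are open, and $\overline E\subset L$.

Define $\ts:E\to L$ to be $\sigma$ on $\Sigma$ and off $W$. On $W_H$, let it be the map to $W_{H'}$ given by
$$u\mapsto u\,(1-1/|u|)\qquad\text{or}\qquad u\mapsto-\overline u\,(1-1/|u|),$$
according to the orientation. This agrees with $\tau$ for real $u$. The map $\ts$ is a proper quasiregular branched covering with the following properties.
\begin{itemize}
\item It equals $A$ on a full neighborhood of each singular point.
\item Its critical values lie in the finite set $Z:=(P\cap L)\cup\Sigma$, and $\ts(Z\cap E)\subset Z$.
\item Every compact subset of $W\setminus\Sigma$ leaves $E$ after boundedly many iterations.
\item $\ts$ and $\sigma$ have the same inverse branches over $D\setminus W$, and these take values in $D\setminus W$.
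\end{itemize}

\begin{proposition}\label{open_unobstructed}
The map $\ts^2$ has no obstruction in $L\setminus Z$.
\end{proposition}

\begin{proof}
Let $a=\{\re u=0,\ \im u>\frac12\}$. This is a union of disjoint arcs, one in each horn, running from $\partial L$ to $\Sigma$. The map $\ts^2$ sends $a\cap\ts^{-2}(L)$ homeomorphically onto $a$, and it preserves each arc and its two sides. Both $L\setminus(Z\cup a)$ and $D\setminus P$ are obtained from $D\setminus(P\cup W)$ by adding collars.

Let $i(\gamma)$ be the geometric intersection number of a curve $\gamma\subset L\setminus Z$ with $a$. If $\gamma$ is in minimal position, then $\ts^{-2}(\gamma)$ meets $a$ in exactly $i(\gamma)$ points. Hence
\begin{equation}\label{count}
\sum_{\gamma'\subset\ts^{-2}(\gamma)}i(\gamma')\le i(\gamma).
\end{equation}
Suppose that $\Gamma$ is an irreducible obstruction.

\smallskip
\noindent\textbf{Case 1:} $i(\gamma)=0$ for some $\gamma\in\Gamma$. By \eqref{count} and irreducibility, the same holds for every curve of $\Gamma$. So we may place $\Gamma$ in $D\setminus(P\cup W)$, where its preimages under $\ts^2$ and $\sigma^2$ coincide. Two essential simple closed curves that miss $a$ and are homotopic in $L\setminus Z$ are homotopic in $L\setminus(Z\cup a)$, and hence in $D\setminus P$. Thus $\Gamma$ is a Thurston obstruction of $\sigma$, contrary to our assumption.

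\smallskip
\noindent\textbf{Case 2:} $i>0$ on $\Gamma$. Take $\gamma\in\Gamma$ with $i(\gamma)$ minimal. By \eqref{count}, exactly one component of $\ts^{-2}(\gamma)$ is homotopic to a curve of $\Gamma$, and $i$ is minimal on that curve too. By irreducibility, $\Gamma$ is a single cycle. Since the spectral radius is at least $1$, all degrees along the cycle are $1$.

Put $\gamma$ in minimal position. For some $p$, it has a degree one lift $\gamma'$ under $\ts^{2p}$ that is homotopic to $\gamma$. This lift meets $a$ in $i(\gamma)$ points, which are mapped bijectively to $\gamma\cap a$. So the components of $\gamma'\setminus a$ are lifts of the components of $\gamma\setminus a$. Both curves are in minimal position, so they are isotopic by an isotopy preserving $a$. We obtain a permutation of the components of $\gamma\setminus a$ that sends each one to a component homotopic to a lift of it.

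Slide the ends of these components along $a$ to $\Sigma$, and push their interiors off $W$. They become arcs in $D\setminus P$ joining vertices of sectors, and this operation commutes with lifting. Taking a power of the permutation, we see that each of these arcs is homotopic to one of its lifts under an iterate of $\sigma$.

As there is no Levy arc, all of them are inessential. So each component of $\gamma\setminus a$ is homotopic to a short arc in one sector. By minimality, it does not return to the same side of the same arc of $a$, so it crosses the sector. Then $\gamma$ winds around a single point of $\Sigma$, which is impossible for a curve of a multicurve.
\end{proof}

\section{Embedding in a rational map}\label{rational_sec}

\begin{proposition}\label{rational_prop}
There are an (anti-)rational map $f$ and quasiconformal homeomorphisms $\phi,\psi$ of $\wC$ with the following properties.
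\begin{enumerate}
\item $\phi\circ\ts=f\circ\psi$ on $E$.
\item $\phi$ and $\psi$ are isotopic relative to $T\cup W\cup P$ and a neighborhood of $\Sigma$.
\item The postcritical set of $f$ accumulates only at one attracting fixed point, and the points of $\phi(\Sigma)$ are repelling periodic points of $f$.
\end{enumerate}
\end{proposition}

The proof occupies this section. The components of $Q$ may be multiply connected, and they need not be mapped to themselves in any natural way. We send all of them into one attracting disk. The price is some extra preimages of closed curves, which we make harmless by giving them a large degree.

\subsection{Extension to the sphere}
Fix a small closed round disk $B\subset\Int Q$, centered at a point that we call $b=0$, and a large integer $N$. We extend $\ts$ to a quasiregular branched covering $G$ of $\wC$.

Let $\gamma$ be a boundary curve of $E$. It covers a boundary curve $\delta$ of $L$, with some degree $k$. Let $V_\delta$ be the component of $\wC\setminus\delta$ that lies on the same side of $\delta$ as $Q$. Choose a small closed disk $B_\delta$, disjoint from $B$, in the interior of the component of $Q$ adjacent to $\delta$. Attach to $\gamma$ a thin collar in $L\setminus(E\cup Z)$, and divide it into three consecutive annuli. Let $G$ map
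\begin{itemize}
\item the first annulus onto $V_\delta\setminus B_\delta$, as a covering of degree $k$;
\item the second onto $B_\delta$, as a branched covering with boundary degrees $k$ and $N$ and with at least two critical values;
\item the third onto $\wC\setminus(B_\delta\cup B)$, as a covering of degree $N$.
\end{itemize}

We also want each point $p\in Z$ to be a critical value. Take a small disk in a collar that is mapped homeomorphically into $\Int Q$. Cut a slit in it, and glue in a sphere that doubly covers $\wC$, branched over $p$ and over a point of $\Int Q$. This changes $G$ only in that disk, and the new critical values other than $p$ lie in $\Int Q$.

The complement of $E$ and the collars is a finite union of planar surfaces, and it contains $Q$ in its interior. Map each of these surfaces onto $B$ as a branched covering, with degree $N$ on every boundary curve and with no critical value in $\frac12B$. After precomposing with a homeomorphism of the surface containing $B$, we may assume that $G(z)=z/2$ or $G(z)=\overline z/2$ on $B$.

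The map $G$ now has the following properties.
\begin{enumerate}
\item[(a)] $G(Q)\subset B$, so the iterates of $G$ converge to $b$ uniformly on $Q$.
\item[(b)] The postcritical set $P_G=P_{G^2}$ is infinite and accumulates only at $b$. It meets $L$ exactly in $Z$, and each component of $Q$ contains at least two of its points.
\item[(c)] If $\gamma\subset L\setminus Z$ is a simple closed curve, then each component of $G^{-1}(\gamma)$ lies in $E$ or in a collar. In each collar, at most one component does not bound a disk in the collar, and that one has degree $N$.
\end{enumerate}
For (c), note that $\gamma$ does not separate $\delta$ from $B_\delta$, since these lie in one component of $Q$. So only the third annulus can contain a non-trivial preimage.

\begin{lemma}\label{G_unobstructed}
If $N$ is large, then $G^2$ has no obstruction in $\wC\setminus P_G$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be an irreducible obstruction. It misses a neighborhood of $b$. By (a), $G^{-2k}(\Gamma)$ misses $Q$ for large $k$. Each curve of $\Gamma$ is homotopic to a component of this set, so we may assume that $\Gamma\subset L$. By (b), $\Gamma$ is a multicurve in $L\setminus Z$, and two essential simple closed curves in $L\setminus Z$ that are homotopic in $\wC\setminus P_G$ are homotopic in $L\setminus Z$.

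The collars contain no point of $P_G$. So a curve bounding a disk in a collar is trivial, and so are its preimages. By (c), the matrix of $\Gamma$ for $G^2$ exceeds its matrix for $\ts^2$ by at most $C/N$ in each entry, where $C$ depends only on $\ts$.

The multicurves in $L\setminus Z$ give only finitely many matrices for $\ts^2$, because their size and the degrees involved are bounded. By Proposition~\ref{open_unobstructed}, all these matrices have spectral radius less than $1$. This remains true after a perturbation of size $C/N$, if $N$ is large.
\end{proof}

\subsection{Taking a square root}
By Theorem~\ref{CT_thm}, there is a c-equivalence $(\phi_0,\phi_2)$ between $G^2$ and a rational map $F$. Choose an orientation-preserving homeomorphism $\phi_1$ such that $g_0=\phi_0\circ G\circ\phi_1^{-1}$ is (anti-)rational. Then $g_1=\phi_1\circ G\circ\phi_2^{-1}$ is (anti-)rational as well, since $g_0\circ g_1=F$.

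Lifting the isotopy from $\phi_0$ to $\phi_2$, we get $\phi_3$, isotopic to $\phi_1$, with $\phi_2\circ G=g_0\circ\phi_3$. Thus $(\phi_1,\phi_3)$ is a c-equivalence between $G^2$ and $g_1\circ g_0$. By the uniqueness part of Theorem~\ref{CT_thm}, we may compose $\phi_1$ with a M\"obius map so that it is isotopic to $\phi_0$ relative to $P_G$ and a neighborhood of $b$. Let $f=\phi_0\circ G\circ\phi_1^{-1}$ for this choice of $\phi_1$.

After an isotopy, $\phi_0$ is quasiconformal, and then so are its successive lifts through $G$ and $f$. By (a), two consecutive lifts $\phi,\psi$ of high order satisfy
\begin{equation}\label{first_pair}
\phi\circ G=f\circ\psi,\qquad\phi\text{ is isotopic to }\psi\text{ rel }Q\cup Z.
\end{equation}
The postcritical set of $f$ accumulates only at $\phi(b)$. So every other cycle of $f$ is repelling or contains a critical point. Since $G$ is locally injective on $\Sigma$, the points of $\phi(\Sigma)$ are repelling. This proves property~(3).

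\subsection{Matching near the singular points}
For $s\in\Sigma$, let $U_s=\{|z|<\epsilon\}$ and $U'_s=\{|z|<\epsilon/2\}$, with $\epsilon$ small. Let $U$ and $U'$ be the unions of these disks, so that $G(U')=U$. After an isotopy of $\phi$ supported near $\Sigma$, and the lifted isotopy of $\psi$, we may assume that the $\phi(U_s)$ are small round disks in linearizing coordinates of $f$, that $\phi$ is smooth on $\partial U$, and that $\psi(U'_s)\Subset\phi(U_s)$.

Define a homeomorphism $\chi$ to be $\phi$ outside $U$. On each annulus $U_s\setminus U'_s$, let $\chi$ be a quasiconformal interpolation between $\phi$ on $\partial U_s$ and $\psi$ on $\partial U'_s$. By \eqref{first_pair}, the isotopy classes of $\chi$ and $\psi$ on $\wC\setminus U'$, relative to $\partial U'\cup Q\cup Z$, differ by Dehn twists about the circles $\partial U'_s$. We choose the interpolation so that the two classes are equal. Finally, extend $\chi$ to $U'$ by the rule $f\circ\chi=\chi\circ G$. The result is quasiconformal, because $G$ and $f$ are (anti-)conformal there.

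The map $\chi$ is isotopic to $\phi$ rel $Q\cup Z$, so it has a lift $\chi_1$ isotopic to $\psi$. This lift equals $\chi$ on $U'$, and it equals $\psi$ outside $G^{-1}(U)$. The other components of $G^{-1}(U)$ are disks that miss $Q$ and contain at most one point of $Z$. Hence $\chi$ and $\chi_1$ are isotopic rel $\overline{U'}\cup Q\cup Z$. We rename them $\phi$ and $\psi$.

\subsection{Matching on the horns}
From now on we lift through $\ts$ only. The isotopy from $\phi$ to $\psi$ is constant on $\partial L$ and on the critical values of $\ts$. So it lifts, through $\ts$ and $f$, to an isotopy of $\psi|_E$ that is constant on $\partial E$. Extend it by the constant isotopy outside $E$. It ends at a quasiconformal map $\psi'$ with $\psi\circ\ts=f\circ\psi'$ on $E$.

Replace $(\phi,\psi)$ by $(\psi,\psi')$ and repeat. At each stage the isotopy is constant on $\overline{U'}\cup Q\cup Z$. After $k$ stages it is also constant at all points that leave $E$ in fewer than $k$ iterations. For large $k$ these include $W\setminus U'$. Since $T\cup P\subset Q\cup W\cup Z$, the proof of Proposition~\ref{rational_prop} is complete.\qed

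\section{Restoring the droplet}\label{close_sec}

Let $f,\phi,\psi$ be given by Proposition~\ref{rational_prop}, with the attracting fixed point placed at $\infty$. Put $D_1=\phi(D)=\psi(D)$ and
$$\sigma_1=\phi\circ\sigma\circ\psi^{-1}:\overline{D_1}\to\wC.$$
This model is equivalent to $\sigma$ if $\phi(T^0)$ is given the structure transported by $\phi$. It coincides with $f$ on $D_1\setminus Y$, where
$$Y=\psi\bigl(Q\cup W\cup\sigma^{-1}(Q)\bigr).$$
The set $Y$ is compact, and $Y\setminus\phi(\Sigma)$ lies in the tiling set of $\sigma_1$.

\subsection{An invariant David coefficient}
Spread the structure on $\phi(T^0)$ over the tiling set by pulling back under $\sigma_1$, and use the standard structure elsewhere. This defines a $\sigma_1$-invariant Beltrami coefficient $\mu$, whose dilatation is locally bounded on the tiling set.

On $\psi(Q\cup\sigma^{-1}(Q))$ the dilatation is bounded. On $\phi(W)$, the map $\sigma_1$ is $\tau$ in the coordinate $u\circ\phi^{-1}$. So $\mu$ is the Beltrami coefficient of this coordinate. By \eqref{m_dil} and the H\"older continuity of $\phi$,
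$$K_\mu(x)\le C\Bigl(1+\log^+\frac1{\dist(x,\phi(\Sigma))}\Bigr),\qquad x\in Y.$$
Every other point of the tiling set is carried into $Y$ by an iterate of $f$, which does not change the dilatation. Therefore there is $c>0$ such that, for large $t$,
\begin{equation}\label{level_set}
\{K_\mu>t\}\subset\bigcup_{s\in\phi(\Sigma)}\ \bigcup_{k\ge0}f^{-k}\bigl(\{|x-s|<e^{-ct}\}\bigr).
\end{equation}

\begin{lemma}\label{area_lemma}
There are $C,\beta>0$ such that, for $s\in\phi(\Sigma)$ and small $\epsilon$,
$$\sum_{k\ge0}\area f^{-k}\bigl(\{|x-s|<\epsilon\}\bigr)\le C\epsilon^\beta.$$
\end{lemma}

\begin{proof}
Choose $\rho$ so small that the disk $V=\{|x-s|<2\rho\}$ contains no postcritical point other than $s$. Its iterated preimages lie in a fixed bounded set. Each component $V'$ of $f^{-k}(V)$ is a disk on which $f^k-s$, or its complex conjugate, is the $j$-th power of a univalent map. A critical point that lands on $s$ is not periodic, so an orbit landing on $s$ meets it at most once. Hence $j$ is bounded by a constant $j_0$.

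The point $s$ lies in the Julia set. So the basin of $\infty$ contains a small disk $\Delta\subset\{|x-s|<\rho\}$ whose preimages $f^{-k}(\Delta)$, $k\ge0$, are pairwise disjoint. By the Koebe distortion theorem,
$$\area\bigl(V'\cap f^{-k}(\{|x-s|<\epsilon\})\bigr)\le C'\epsilon^{2/j_0}\area\bigl(V'\cap f^{-k}(\Delta)\bigr),$$
with $C'$ independent of $k$ and $V'$. The sets on the right are disjoint and lie in a bounded set. Summing over $k$ and $V'$ proves the lemma.
\end{proof}

\subsection{The conformal model}

\begin{proof}[Proof of Theorem~\ref{thm_real}]
Necessity is Proposition~\ref{necessity}. For sufficiency, \eqref{level_set} and Lemma~\ref{area_lemma} allow us to apply Theorem~\ref{David_thm} to $\mu$. Let $h$ be the solution, and put
$$\sigma_2=h\circ\sigma_1\circ h^{-1},\qquad D_2=h(D_1).$$
The pair $(h\circ\phi,\,h\circ\psi)$ is an equivalence between $\sigma$ and $\sigma_2$, where the droplet of $\sigma_2$ has the structure inherited from $\wC$. It remains to verify Definition~\ref{conf_def}.

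We first show that $\sigma_2$ is (anti-)holomorphic on $D_2$. On the tiling set, $h$ is locally quasiconformal and $\sigma_1$ is locally quasiregular, so this follows from the invariance of $\mu$. Near any other non-critical point of $D_1$, we have $\sigma_1=f$. There $h\circ f$, or its complex conjugate, is a homeomorphic $W^{1,1}_{\rm loc}$ solution of the same Beltrami equation as $h$. So the second part of Theorem~\ref{David_thm} applies. The finitely many critical points are removable.

Next, consider a point of $\partial T^0$. Glue a half-neighborhood of it in $T^0$ to a half-neighborhood of its $\sigma$-image, by the analytic identification $\sigma|_{\partial T^0}$. In the orientation-reversing case, give the second piece the conjugate structure. Map the first piece by $h\circ\phi$, and the second by $h\circ\phi$ followed by the branch of $\sigma_2^{-1}$ at the boundary. This gives an embedding that is conformal off an analytic arc, and hence conformal. Thus $\partial D_2$ is real-analytic away from its singular points.

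Define $R_2=h\circ\psi\circ R$ on $X^+$ and $R_2=h\circ\phi\circ R$ on $X^-$. The two formulas agree on $\partial X^+$ and define a branched covering. Give $X$ the complex structure that makes $R_2$ holomorphic. Then $\sigma_2=R_2\circ\eta\circ(R_2|_{X^+})^{-1}$. So $\eta$ is (anti-)holomorphic off $\partial X^+$, and hence everywhere.

Finally, $\phi=\psi$ on $W$ and near $\Sigma$. So $\sigma_2$ is topologically conjugate there to the normal form of Lemma~\ref{normal_form}, by a map that is conformal in the coordinates $u$. Let $V$ be the union of the two quadrants $\{\pm\re u>\frac12\}$ in a given sector and the small part of the sector between them. The local branch of $\sigma_2^{-2}$ maps $V$ into itself. The quotient is a compact annulus, coming from $z\mapsto z/4$, with a half-infinite cylinder attached to each boundary curve. It is therefore conformally isomorphic to $\C/2\Z$. Lifting this isomorphism gives a Fatou coordinate on $V$.
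\end{proof}

\section{Applications}\label{appl_sec}

\subsection{Critical values in the droplet}

\begin{proof}[Proof of Corollary~\ref{cor_escape}]
Here $D\setminus P=D$ contains no multicurve, and an arc is determined up to homotopy by its two sectors. Each component of $\sigma^{-2}(D)$ is mapped homeomorphically onto a component of $D$.

Suppose that a component of $\sigma^{-2}(D)$ reaches the vertices of two different sectors. An arc in it joining these vertices is mapped by $\sigma^2$ to an arc with the same ends. So it is a Levy arc. Conversely, the two sectors of a Levy arc are different. They are joined by a lift of the arc under an even iterate of $\sigma$, and this lift lies in $\sigma^{-2}(D)$. Theorem~\ref{thm_real} completes the proof.
\end{proof}

Suppose now that $R$ has degree one on each component of $X$. In a conformal model, $\eta$ is then piecewise (anti-)M\"obius.

In the orientation-reversing case, the components of $D$ become round disks. The condition of Corollary~\ref{cor_escape} says that no two disks touch twice. So every simple plane graph is the contact graph of a circle packing whose interstices have prescribed conformal types, and the packing is unique (compare \cite{Bro86}). If there are no contacts, this is Koebe's theorem on finitely connected circle domains.

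In the orientation-preserving case, take $2g$ disks with disjoint closures, exchanged in pairs. Then $T/\sigma$ is an arbitrary closed Riemann surface of genus $g$, and its realization is a Schottky group.

\subsection{Pinching}

\begin{proof}[Proof of Corollary~\ref{cor_pinch}]
We first make the definition of $\sigma'$ precise. Each half of a crosscut lifts through $R$ to an arc in $X^-$ starting on $\partial X^+$. Let $\chi_t$, $0\le t\le1$, be an isotopy of $X$, supported near these lifts, that pushes thin fingers of $X^+$ along them. At $t=1$ the two fingers belonging to a crosscut reach the points over its midpoint. The data $\chi_t(X^+)$, $\chi_t\circ\eta\circ\chi_t^{-1}$ and $R$ define models $\sigma_t$, and $\sigma'=\sigma_1$.

The crosscuts avoid $P$, so the support of the isotopy can be chosen to miss $R^{-1}(P)$. Then all the $\sigma_t$ have postcritical set $P$. The maps $\chi_t$ identify the surfaces $D_t\setminus P$. The homotopy classes and degrees of the preimages of a closed curve vary continuously with $t$, so they are constant. Thus $\sigma'$ and $\sigma$ have the same Thurston matrices. By Lemma~\ref{fatou_auto} and Proposition~\ref{necessity}, $\sigma'$ has no Thurston obstruction. The result follows from Theorem~\ref{thm_real}.
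\end{proof}

\begin{thebibliography}{LLMM2}

\bibitem[AIM09]{AIM09} K.~Astala, T.~Iwaniec, G.~Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[Bro86]{Bro86} R.~Brooks, Circle packings and co-compact extensions of Kleinian groups, \emph{Invent. Math.} 86 (1986).

\bibitem[BP94]{BP94} S.~Bullett, C.~Penrose, Mating quadratic maps with the modular group, \emph{Invent. Math.} 115 (1994).

\bibitem[CT11]{CT11} G.~Cui, L.~Tan, A characterization of hyperbolic rational maps, \emph{Invent. Math.} 183 (2011); arXiv:math/0703380.

\bibitem[CT18]{CT18} G.~Cui, L.~Tan, Hyperbolic-parabolic deformations of rational maps, \emph{Sci. China Math.} 61 (2018); arXiv:1501.01385.

\bibitem[Dav88]{Dav88} G.~David, Solutions de l'\'equation de Beltrami avec $\|\mu\|_\infty=1$, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 13 (1988).

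\bibitem[DH93]{DH93} A.~Douady, J.~H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} 171 (1993).

\bibitem[Gey20]{Gey20} L.~Geyer, Classification of critically fixed anti-rational maps, preprint, 2020.

\bibitem[Gus83]{Gus83} B.~Gustafsson, Quadrature identities and the Schottky double, \emph{Acta Appl. Math.} 1 (1983).

\bibitem[Ha\"i98]{Hai98} P.~Ha\"issinsky, Chirurgie parabolique, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 327 (1998).

\bibitem[Laz26]{Laz26} K.~Lazebnik, Dynamics of hyperbolic Schwarz reflections, arXiv:2609.40196.

\bibitem[LMM21]{LMM21} K.~Lazebnik, N.~G. Makarov, S.~Mukherjee, Univalent polynomials and Hubbard trees, \emph{Trans. Amer. Math. Soc.} 374 (2021); arXiv:1908.05813.

\bibitem[LLMM1]{LLMM1} S.-Y. Lee, M.~Lyubich, N.~G. Makarov, S.~Mukherjee, Dynamics of Schwarz reflections: the mating phenomena, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023).

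\bibitem[LLMM2]{LLMM2} S.-Y. Lee, M.~Lyubich, N.~G. Makarov, S.~Mukherjee, Schwarz reflections and the Tricorn, arXiv:1812.01573.

\bibitem[LM16]{LM16} S.-Y. Lee, N.~G. Makarov, Topology of quadrature domains, \emph{J. Amer. Math. Soc.} 29 (2016); arXiv:1307.0487.

\bibitem[LLM22]{LLM22} R.~Lodge, Y.~Luo, S.~Mukherjee, Circle packings, kissing reflection groups and critically fixed anti-rational maps, \emph{Forum Math. Sigma} 10 (2022).

\bibitem[LLM24]{LLM24} Y.~Luo, M.~Lyubich, S.~Mukherjee, A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences, arXiv:2408.00204.

\bibitem[LMMN]{LMMN} M.~Lyubich, S.~Merenkov, S.~Mukherjee, D.~Ntalampekos, David extension of circle homeomorphisms, welding, mating, and removability, arXiv:2010.11256.

\bibitem[Mas70]{Mas70} B.~Maskit, On boundaries of Teichm\"uller spaces and on Kleinian groups. II, \emph{Ann. of Math.} 91 (1970).

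\bibitem[McM94]{McM94} C.~T. McMullen, \emph{Complex dynamics and renormalization}, Princeton University Press, 1994.

\bibitem[Mil06]{Mil06} J.~Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[PT98]{PT98} K.~Pilgrim, L.~Tan, Combining rational maps and controlling obstructions, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem[RM25]{RM25} Rashmita, S.~Mukherjee, On topology and singularities of quadrature domains, arXiv:2509.21468.

\bibitem[Sak91]{Sak91} M.~Sakai, Regularity of a boundary having a Schwarz function, \emph{Acta Math.} 166 (1991).

\bibitem[Str84]{Str84} K.~Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem[ZJ09]{ZJ09} G.~Zhang, Y.~Jiang, Thurston type theorem for sub-hyperbolic rational maps, arXiv:0811.3042.

\end{thebibliography}

\end{document}
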